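\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}

\begin{document}
\title[Critical self-attracting Wiener paths]
{The critical point of self-attracting\\ Wiener paths with long memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We perturb Wiener measure by the attractive pair potential
$-|x|^{-2\theta}(1+|t|)^{-\gamma}$, a class which contains the
three-dimensional polaron with slowly decaying memory. For $\gamma$
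slightly larger than $2-\theta$ we prove that the self-trapping
transition is sharp and continuous. Below a single critical coupling the
increments satisfy a functional central limit theorem, and above it they
have bounded variance. The effective mass and the localization length
diverge at the transition, with power-law bounds. At the critical
coupling the mean square displacement is of exact order
$t^{(2-\gamma)/\theta}$ and the scaling limits are not Gaussian.
\end{abstract}

\maketitle

\section{Introduction}
Gibbs measures on path space appear when a Bose field is integrated out
of the Feynman--Kac formula for a quantum particle coupled to it. If
there is no external potential, one is left with Wiener measure $\mu$
weighted by an energy which depends only on the increments of the path:
\begin{equation}\label{eq:model}
\begin{gathered}
\mu_{\lambda,J}(dx)=\frac{e^{-\lambda H_J(x)}}{Z_J}\,\mu(dx),\\
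H_J(x)=\iint_{s<t,\ s,t\in J}W(x_t-x_s,t-s)\,ds\,dt .
\end{gathered}
\end{equation}
Here $J$ is a bounded interval and $\lambda>0$. The basic problem is to
describe the path at large times in the limit $J\uparrow\R$. When it is
diffusive, the inverse of the diffusion constant $D(\lambda)$ is the
path-integral expression for the effective mass of the
particle~\cite{Spohn87}.

The diffusive regime has been studied extensively. Betz and
Spohn~\cite{BS} proved a central limit theorem (CLT) under an infrared
condition. Gubinelli~\cite{Gub} treated the increments as a
one-dimensional spin system and obtained existence, uniqueness, a lower
bound on $D$ and a CLT from the time decay of $W$ and of its Hessian.
Mukherjee~\cite{Muk} covered bounded potentials decaying like a power
larger than two. The Fr\"ohlich polaron, $W=-e^{-|t|}/|x|$ in $d=3$, was
treated by Mukherjee and Varadhan~\cite{MV} and by Betz and
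Polzer~\cite{BP}. The decay of $D(\lambda)$ as $\lambda\to\infty$ is
estimated in~\cite{Sellke,BMSV,BSS}, and repulsive interactions are
considered in~\cite{SS}.

When an attractive $W$ decays more slowly than $|t|^{-2}$, the particle
may instead trap itself at a \emph{finite} coupling. This possibility
was discussed by Spohn~\cite{Spohn86}, as a roughening transition, and
by Fisher and Zwerger~\cite{FZ}; see also the review~\cite{GL}. One
would like to know whether the diffusive phase ends where the localized
one begins, whether the effective mass diverges or jumps there, and how
the critical path behaves. We are not aware of a model of the
form~\eqref{eq:model} with such a transition for which these questions
have been answered.

We answer them for
\begin{equation}\label{eq:W}
W(x,t)=-\frac{1}{|x|^{2\theta}(1+|t|)^{\gamma}},\qquad
0<\theta<\min(1,d/2),\quad \gamma=2-\theta+\eps,
\end{equation}
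where $x\in\R^d$ and $\eps>0$ is small but fixed. We show that there is
$\lambda_c\in(0,\infty)$ such that, in infinite volume and for $t\ge1$,
$$
\E|x_t-x_0|^2\asymp
\begin{cases}
t&\text{if }\lambda<\lambda_c,\\
t^{(2-\gamma)/\theta}&\text{if }\lambda=\lambda_c,
\end{cases}
\qquad
\sup_t\E|x_t-x_0|^2<\infty\quad\text{if }\lambda>\lambda_c .
$$
The effective mass diverges as $\lambda\uparrow\lambda_c$, and the
localization length diverges as $\lambda\downarrow\lambda_c$. For the
Coulomb potential in $d=3$ we have $\gamma=3/2+\eps$ and
$\lambda_c\sim3\sqrt{2\pi}\,\eps$, and the critical mean square
displacement is of order $t^{4-2\gamma}$. The precise statements are
Thms.~\ref{th:main} and~\ref{th:near}.

Our starting point is the representation of~\eqref{eq:model} as a
mixture of Gaussian measures indexed by a point process of intervals.
This representation and the decomposition into clusters of overlapping
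intervals are due to Mukherjee and Varadhan~\cite{MV} and were developed
in~\cite{BP}. Monotonicity of the point process was used in~\cite{BMSV};
see also~\cite{SO}, and~\cite{BK} for a related representation of
gradient fields. We read the intervals as long edges of a random
electrical network. At $\lambda_c$ this network is a dependent analogue
of inverse-square long-range percolation, whose resistances are studied
in~\cite{DFH}.

The mean number $\beta(t)$ of edges of length about $t$ in an interval
of length $t$ acts as a running coupling. We prove a discrete version of
the equation
$$
\frac{d\log\beta}{d\log t}\approx\frac{2\theta^2}{d}\,\beta-\eps ,
$$
which has the form found by Kosterlitz~\cite{Kost} for long-range spin
chains. If $\beta$ stays near the unstable fixed point at all scales,
the exponent of the displacement is $(2-\gamma)/\theta$, with no
correction of higher order in $\eps$. An approximate flow cannot exclude
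that this happens for a whole interval of couplings. We exclude it by
showing, through correlation inequalities, that the response to a change
of $\lambda$ grows like a power of the scale.

Our method needs $\eps$ small, and we say nothing about the transition
in the rest of the range $2-\theta<\gamma<2$. We consider only free
boundary conditions. The two powers between which we bound the
divergence of the mass do not coincide.

\subsection*{Plan of the paper}
Sec.~\ref{sec:net} introduces the networks and Sec.~\ref{sec:gibbs} the
measures on them. Sec.~\ref{sec:apriori} contains bounds which hold as
long as the running coupling is small. Its flow is computed in
Sec.~\ref{sec:flow}, and the response to $\lambda$ is bounded below in
Sec.~\ref{sec:response}. Sec.~\ref{sec:loc} follows the flow into the
localized phase. The main theorems are stated and proved in
Sec.~\ref{sec:critical}.

\section{Increments and electrical networks}
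\label{sec:net}
We fix $d$ and $\theta$, assume $0<\eps\le\theta/8$, and put
$$
p=d/2,\qquad \sigma=2-\gamma=\theta-\eps,\qquad
\kappa=\sigma/\theta,\qquad g(t)=(1+|t|)^{-\gamma}.
$$
Constants $C$ depend only on $d$ and $\theta$, except as shown by
subscripts. As in~\cite{Gub}, the variables are the increments
$X_{st}=x_t-x_s$.

An \emph{edge} is a triple $e=(s,t,u)$ with endpoints $s<t$, length
$|e|=t-s$ and conductance $u>0$. It \emph{covers} the points of $(s,t)$.
It is \emph{inside} an interval $I$ if $[s,t]\subset I$, and it
\emph{touches} $I$ if one of its endpoints is interior to $I$. For a
finite configuration $\omega$ of edges, define a number $w(\omega)$ and
a Gaussian probability measure $\mu^\omega$ by
$$
w(\omega)\,\mu^\omega(dx)=\prod_{(s,t,u)\in\omega}e^{-u|X_{st}|^2/2}\,\mu(dx).
$$
The $d$ components are independent under $\mu^\omega$. Each component of
$X_{st}$ has variance $R_\omega(s,t)$, the effective resistance between
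$s$ and $t$ in the network formed by the edges of $\omega$ and by the
real line, seen as a wire of unit resistance per unit length. Thus
$R_\omega$ is a metric, it decreases when edges are added, and
$R_\omega(s,t)\le|t-s|$. We write $R_I$ for the resistance between the
ends of $I$ when only the edges of $\omega$ inside $I$ are kept.

Gaussian integration gives, for $e=(s,t,u)$,
\begin{gather}
w(\omega+e)=w(\omega)\varphi_e(\omega),\qquad
\varphi_e(\omega):=(1+uR_\omega(s,t))^{-p},\label{eq:phi}\\
R_{\omega+e}(s',t')=R_\omega(s',t')-\frac{uG^2}{1+uR_\omega(s,t)},
\label{eq:rank}
\end{gather}
where
$2G=R_\omega(s',t)+R_\omega(s,t')-R_\omega(s',s)-R_\omega(t,t')$.
By the triangle inequality, $|G|\le R_\omega(s,t)\wedge R_\omega(s',t')$.
Note that $\varphi_e$ is increasing in $\omega$.

On edges we use the measure
$$
m(de)=2^{-\theta}\Gamma(\theta)^{-1}g(t-s)\,u^{\theta-1}\,ds\,dt\,du .
$$
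For $S>0$, the substitution $b=uS/(1+uS)$ gives
\begin{equation}\label{eq:beta}
\frac{u^{\theta-1}\,du}{2^\theta\Gamma(\theta)(1+uS)^{p}}
=c_0S^{-\theta}\,\nu(db),\qquad
c_0=\frac{\Gamma(p-\theta)}{2^\theta\Gamma(p)},
\end{equation}
where $\nu$ is the $\mathrm{Beta}(\theta,p-\theta)$ law. Its first two
moments satisfy
\begin{equation}\label{eq:moments}
b_1=\theta/p,\qquad (p+1)b_2=(\theta+1)b_1 .
\end{equation}

\section{Gibbs measures}
\label{sec:gibbs}
Let $\Lambda$ be a measurable set of edges inside a bounded interval,
and let $\zeta$ be a finite configuration of \emph{frozen} edges. The
\emph{state} $\PP_{\Lambda,\zeta}$ is the law of the random
configuration $\omega\subset\Lambda$ given by
$$
\E_{\Lambda,\zeta}F\ \propto\ \sum_{n\ge0}\frac{\lambda^n}{n!}
\int_{\Lambda^n}F(\omega)\,w(\omega+\zeta)\,m(de_1)\cdots m(de_n),
\qquad\omega=\{e_1,\dots,e_n\}.
$$
The \emph{free state} $\PP_J$ has $\zeta=\emptyset$, with $\Lambda$ the
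set of all edges inside $J$. We write $\PP_\ell=\PP_{[0,\ell]}$. Since
$|x|^{-2\theta}=2^{-\theta}\Gamma(\theta)^{-1}\int_0^\infty
u^{\theta-1}e^{-u|x|^2/2}du$, expanding the exponential
in~\eqref{eq:model} gives the representation of~\cite{MV}:
\begin{equation}\label{eq:mixture}
\mu_{\lambda,J}=\int\mu^\omega\,\PP_J(d\omega).
\end{equation}

Given that $\omega\cap\Lambda'=\omega'$, the remaining edges have law
$\PP_{\Lambda\setminus\Lambda',\zeta+\omega'}$. By~\eqref{eq:phi},
\begin{equation}\label{eq:gnz}
\E_{\Lambda,\zeta}\sum_{e\in\omega}f(e,\omega-e)
=\lambda\int_\Lambda\E_{\Lambda,\zeta}
[f(e,\omega)\varphi_e(\omega+\zeta)]\,m(de),
\end{equation}
and weighting $\PP_{\Lambda,\zeta}$ by $\varphi_e(\omega+\zeta)$ gives
$\PP_{\Lambda,\zeta+e}$. If $N$ is the number of edges of $\omega$, then
$\lambda\partial_\lambda\E F=\Cov(F,N)$.

\begin{lemma}\label{lem:short}
All states are well defined and $N$ has all moments. If $\zeta$ does not
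touch an interval $I$ of length $\ell$, then
$$
\PP_{\Lambda,\zeta}(\omega\text{ does not touch }I)^{-1}\le
\sum_{n\ge0}\frac{[C\lambda(\ell+\ell^{1-\theta})]^n}{(n!)^{1-\theta}} .
$$
\end{lemma}
\begin{proof}
Freeze the edges which do not touch $I$. The inverse of the conditional
probability is $\sum_n\frac{\lambda^n}{n!}\int\prod_{j\le n}
\varphi_{e_j}\,m(de_j)$, where the $e_j$ touch $I$ and $\varphi_{e_j}$
is computed in the presence of the frozen edges and of
$e_1,\dots,e_{j-1}$. Let $s\in I$ and $t$ be the endpoints of $e_j$, and
let $F$ consist of $\partial I$ and the earlier endpoints, so that
$|F|\le2j$. Short-circuit the points at distance at least
$h=|t-s|\wedge\dist(s,F)$ from $s$. This shows that $R(s,t)\ge h/2$.
Since $\int_I\dist(s,F)^{-\theta}ds\le Cj^\theta\ell^{1-\theta}$,
eq.~\eqref{eq:beta} bounds the integral over $e_j$ by
$Cj^\theta(\ell+\ell^{1-\theta})$. The same bound shows that the free
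normalization is finite for every $\lambda$, and
$w(\omega+\zeta)\le w(\omega)$ gives the general case.
\end{proof}

An \emph{exploration} reveals $\omega$ on a sequence of sets of edges,
each chosen according to what has been seen so far, and stops after a
random finite number of steps. Given its outcome, the remaining edges
are again distributed according to a state.

\begin{lemma}\label{lem:mono}
The state $\PP_{\Lambda,\zeta}$ increases stochastically with $\lambda$,
$\Lambda$ and $\zeta$, and it dominates the Poisson process on $\Lambda$
of intensity $\lambda\varphi_e(\zeta)m(de)$. If $F_1,F_2$ are increasing
and square integrable and $\mathcal G$ is generated by an exploration,
then
\begin{equation}\label{eq:explore}
\Cov(F_1,F_2)\ge\E\Cov(F_1,F_2\,|\,\mathcal G)\ge0 .
\end{equation}
\end{lemma}
\begin{proof}
We use the comparison theorem of Preston, in the form given by Georgii
and K\"uneth~\cite{GK}. Let two finite point processes have Papangelou
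intensities $\Gamma_1,\Gamma_2$ with respect to the same finite measure.
If $\Gamma_1(e,\omega)\le\Gamma_2(e,\omega')$ whenever
$\omega\subset\omega'$, then the second dominates the first. Our
intensity with respect to $m$ is
$\lambda1_\Lambda(e)\varphi_e(\omega+\zeta)$, and $m$ can be replaced by
the locally finite measure $(1+u)^{-p}m$. This gives the first two
claims.

Weighting a state by a bounded positive increasing function raises its
intensity, so increasing functions are positively correlated. By the
first claim, $\E[F_i|\omega\cap\Lambda']$ is increasing. The formula for
the total covariance then gives~\eqref{eq:explore} for one step of an
exploration. Iterate and use martingale convergence.
\end{proof}

In particular, if $\Lambda$ contains all the edges inside some
non-overlapping intervals, then $\PP_{\Lambda,\zeta}$ dominates the
product of their free states.

\begin{corollary}\label{cor:limit}
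For every $\lambda>0$ the measures $\mu_{\lambda,J}$ converge locally
weakly, as $J\uparrow\R$, to a translation invariant measure
$\mu_\lambda$ on increments. The moments of the increments also
converge.
\end{corollary}
\begin{proof}
The characteristic function of finitely many increments under
$\mu^\omega$ is increasing in $\omega$, so its average increases with
$J$. The bound $R_\omega(s,t)\le|t-s|$ gives tightness and uniform
integrability.
\end{proof}

The next inequality recovers part of what is lost in~\eqref{eq:explore}.

\begin{lemma}\label{lem:feedback}
In a state $\PP_{\Lambda,\zeta}$ let $\Lambda'\subset\Lambda$,
$\eta=\omega\cap\Lambda'$, $\pi=\PP(\eta=\emptyset)$ and
$\PP^0=\PP(\,\cdot\,|\eta=\emptyset)$. For every bounded increasing $f$,
with $\varphi_e=\varphi_e(\omega+\zeta)$,
$$
\Cov(f(\eta),N)\ge\pi^3\lambda\int_{\Lambda'}
\big(f(\{e\})-f(\emptyset)\big)
\big(\E^0\varphi_e+\Cov^0(\varphi_e,N)\big)\,m(de).
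$$
\end{lemma}
\begin{proof}
By linearity we may take $f=1_B$, with $B$ increasing and
$\emptyset\notin B$. Let $\Lambda_B=\{e\in\Lambda':\{e\}\in B\}$ and
$\PP'=\PP_{\Lambda\setminus\Lambda_B,\zeta}$. Then
$\PP(B^c)=\PP'(B^c)/Y$, where
$$
Y=\frac1{\PP(\omega\cap\Lambda_B=\emptyset)}
=\sum_n\frac{\lambda^n}{n!}\int_{\Lambda_B^n}
\E'\,\frac{w(\omega+\zeta+e_1+\dots+e_n)}{w(\omega+\zeta)}\,dm^{\otimes n}.
$$
The ratio is increasing in $\omega$, so every term increases with
$\lambda$, while $\PP'(B^c)$ decreases. Keeping the term $n=1$,
$$
\Cov(1_B,N)\ge\PP(B^c)\frac{\lambda\partial_\lambda Y}{Y}
\ge\pi^2\lambda\int_{\Lambda_B}
\big(\E'\varphi_e+\Cov'(\varphi_e,N)\big)\,m(de).
$$
Finally $\E'\varphi_e\ge\E^0\varphi_e$ and
$\Cov'(\varphi_e,N)\ge\pi\Cov^0(\varphi_e,N)$ by Lemma~\ref{lem:mono}.
\end{proof}

\subsection{Clusters and rings}
Given a family of edges, the \emph{cluster} of a point $v$ is the
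component $(a,a')$ containing $v$ of the set covered by the edges of
$\omega$ in that family. If $v$ is not covered we put $a=a'=v$. We
explore the cluster by revealing the edges which cover $v$, then those
which meet the interval covered so far, and so on. At the end, the
unrevealed edges of the family lie to the left of $a$ or to the right of
$a'$. We call the interval between two successive explored clusters a
\emph{gap}.

The \emph{ring state} $\PP_{\ell,c}$, $c\ge0$, is obtained from
$\PP_\ell$ by adding the frozen edge $(0,\ell,c)$. Its density with
respect to $\PP_\ell=\PP_{\ell,0}$ is proportional to
$(1+cR_{[0,\ell]})^{-p}$. Here and below $R_I$ ignores frozen edges. We
will often use the following property.
\begin{itemize}
\item[\textbf{(R)}] If the edges of $\Lambda$ are inside $I$ and $\zeta$
does not touch $I$, then $\PP_{\Lambda,\zeta}$ is dominated by a ring
state on $I$. They are equal if $\Lambda$ contains all the edges inside
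$I$.
\end{itemize}
Indeed the network outside $I$ acts as a single conductance $c$ between
the ends of $I$.

\section{A priori bounds}
\label{sec:apriori}
Let $r(t)=\E_tR_{[0,t]}$ and $\rho(t)=\sup_{s\le t}r(s)$. By
Lemma~\ref{lem:mono} both are subadditive in $t$ and non-increasing in
$\lambda$. The \emph{running coupling} is
$$
\beta(t)=c_0\lambda\,t^\sigma\rho(t)^{-\theta}\quad(t\ge1),\qquad
\beta(t)=\beta(1)\quad(t<1),
$$
and we put $\hat\beta(t)=\sup_{s\le t}\beta(s)$. We have
$\beta(1)\ge c_0\lambda$ and, for $s\le t$,
\begin{equation}\label{eq:trivial}
\rho(t)\le2(t/s)\rho(s),\qquad
(s/t)\beta(t)\le\beta(s)\le2(t/s)^\eps\beta(t).
\end{equation}

\begin{proposition}\label{prop:apriori}
There is $\beta_0>0$, independent of $\eps$, such that the following
holds whenever $\hat\beta(\ell)\le\beta_0$. Write $\rho=\rho(\ell)$ and
$\beta=\beta(\ell)$, and let $\PP=\PP_{\Lambda,\zeta}$ be any state.
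\begin{itemize}
\item[(a)] If $|t-s|\ge\ell$ and $\zeta$ does not touch
$[s-\ell,s+\ell]$, then for every event $B$
$$
\E[R_{\omega+\zeta}(s,t)^{-\theta};B]
\le(16\PP(B)+C\beta)\rho^{-\theta}\le32\rho^{-\theta}.
$$
\item[(b)] If $\zeta$ does not touch $I$, the mean number of edges of
length at least $\ell$ which touch $I$ is at most $C(1+|I|/\ell)\beta$.
\item[(c)] Suppose that $\zeta$ does not touch $J$. The cluster $\K$ of
a given point, formed by the edges inside $J$ of length at most $\ell$,
satisfies
$$
\PP(|\K|>s)\le C\beta(\ell/s)^{1/4}\quad(s\le\ell),\qquad
\E\rho(|\K|\wedge\ell)\le C\beta\rho .
$$
\item[(d)] $r(\ell)\ge r(s)+r(\ell-s)-C\beta\rho$ for $0\le s\le\ell$.
Moreover $r(\ell)\ge(1-C\beta)\rho$ and $\rho\ge2^{3/4}\rho(\ell/2)$.
\item[(e)] $\Var_\ell R_{[0,\ell]}\le C\beta\rho^2$, and for all $c\ge0$
and $0<\delta\le1$,
$$
\PP_{\ell,c}(|R_{[0,\ell]}-\rho|>\delta\rho)\le C\beta/\delta^2 .
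$$
\end{itemize}
\end{proposition}

\begin{proof}
We use three auxiliary quantities. Let $z(\ell)$ be the supremum of
$\E R_{\omega+\zeta}(s,t)^{-\theta}$ over the situations described in
(a). It is non-increasing in $\ell$. Let $q(\ell)$ be the supremum, over
intervals $I$ of length $\ell$ and states whose frozen edges do not
touch $I$, of the probability that the middle third of $I$ is covered by
edges of $\omega$ inside $I$. Let
$h(\ell)=\sup_c\PP_{\ell,c}(R_{[0,\ell]}<\rho/2)$. Along with (a)--(e)
we prove $q(\ell),h(\ell)\le C\beta$.

For $\ell\le2$, Lemma~\ref{lem:short} shows that the intervals concerned
are not touched, except with probability $C\lambda\le C\beta$. This
gives (a), (d), (e) and the bounds on $q$ and $h$. Then (b) and (c)
follow as in Steps 1 and 2 below.

Now let $\ell>2$ and assume all the claims up to $\ell/2$. The constants
are chosen in the order of the steps, each depending only on the earlier
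ones, and $\beta_0$ is chosen last. For $t\le\ell$ the induction
hypothesis gives
\begin{equation}\label{eq:ind}
z(t)\le z(t/2)\le64\rho(t)^{-\theta},\qquad
\rho(t)\le4(t/\ell)^{3/4}\rho .
\end{equation}

\emph{Step 1: long edges.} By~\eqref{eq:gnz} and~\eqref{eq:beta}, the
mean number in (b) is at most
$$
2c_0\lambda\int_\ell^\infty g(t)\,dt\int_I
z(\ell\wedge\dist(s,\partial I))\,ds
\le C\lambda(1+\ell)^{\sigma-1}(\ell+|I|)\rho^{-\theta}.
$$
We used~\eqref{eq:ind}, \eqref{eq:trivial} and $\theta<1$. This proves
(b).

\emph{Step 2: clusters.} Split the middle third of $I$ into two
intervals $I_1,I_2$ of length $\ell/6$. Suppose that it is covered by
edges inside $I$, all shorter than $\ell/18$. Then the middle third of
each $I_i$ is covered by edges inside $I_i$. Conditioning on the edges
which do not touch $I_2$, we get
$$
q(\ell)\le q(\ell/6)^2+C\beta .
$$
This reproduces the bound on $q$ if $\beta_0$ is small.

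If the cluster of $v$ in (c) is longer than $s$, it contains one of the
two open intervals of length $s/2$ adjacent to $v$. Either the event
defining $q(s/2)$ occurs there, or the interval meets an edge with
length in $[s/6,\ell]$. By (b), the edges with length in $[t,2t]$
contribute at most $C\beta(t)\le C\beta(\ell/t)^{1/8}$. Summing over
dyadic $t$ gives the first bound in (c). The second follows
by~\eqref{eq:ind}.

\emph{Step 3: the mean.} Under $\PP_\ell$ explore the cluster
$\K=(a,a')$ of $s$. The intervals $[0,a]$ and $[a',\ell]$ carry free
states and are in series. By subadditivity,
$$
r(\ell)\ge\E[r(a)+r(\ell-a')]\ge r(s)+r(\ell-s)-2\E\rho(|\K|).
$$
This is the first claim in (d). The others follow by taking the supremum
over $s$ and by taking $s=\ell/2$.

\emph{Step 4: the variance.} Under $\PP_\ell$, the resistance
$R_{[0,\ell]}$ is dominated by the sum of two independent free
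resistances of length $\ell/2$. Hence
$$
\Var_\ell R\le2\Var_{\ell/2}R+4r(\ell/2)^2-r(\ell)^2
\le2\Var_{\ell/2}R+C\beta\rho^2 .
$$
As $\rho\le2\rho(\ell/2)$, we have $\beta(\ell/2)\le2^\eps\beta$. So
$2\beta(\ell/2)\rho(\ell/2)^2\le2^{-3/8}\beta\rho^2$ by (d), and the
variance bound is reproduced if its constant is large enough.

\emph{Step 5: rings.} Under $\PP_{\ell,c}$ explore the cluster $\K$ of
$\ell/2$. Except with probability $C\beta$ we have
$\rho(|\K|)\le\rho/100$. The two remaining intervals then have lengths
$\ell_i\in[\ell/4,\ell/2]$ with $\rho(\ell_i)\ge0.49\rho$. Let $R_1,R_2$
be their resistances and let $B_i=\{R_i<\rho(\ell_i)/2\}$. By (R),
$B_1\cap B_2$ has conditional probability at most $h(\ell_1)h(\ell_2)$.

Given the rest, the first interval is in a ring state with conductance
$c'\le1/R_2$. By Jensen's inequality its density with respect to the
free state is at most $(1+c'\rho)^p$, which is bounded on $B_2^c$. Steps
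3 and 4 therefore give $\PP(B_2^c,\,R_1<0.9\rho(\ell_1))\le C\beta$, and
the same holds with the indices exchanged. Outside these three events
$R_1+R_2\ge0.88\rho$. Thus
$$
h(\ell)\le\sup_{\ell/4\le t\le\ell/2}h(t)^2+C\beta ,
$$
which reproduces the bound on $h$. On $\{R_{[0,\ell]}\ge\rho/2\}$ the
density of $\PP_{\ell,c}$ with respect to $\PP_\ell$ is at most $2^p$.
Chebyshev's inequality completes (e).

\emph{Step 6: negative moments.} Let $e$ be an edge between $s$ and $t$
with conductance $u$, and work under $\PP_{\Lambda,\zeta+e}$. Its frozen
edges touch neither $I_+=[s,s+\ell]$ nor $I_-=[s-\ell,s]$. Reveal the
edges of length at least $\ell/8$ touching $I_+$, and then the clusters
of $s+\ell/4$ and $s+3\ell/4$ formed by the edges inside $I_+$. Except
with probability $C\beta$ there is no such long edge and both clusters
have length at most $\ell/8$. The gap between them has length in
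$[\ell/4,\ell/2]$ and is touched only by edges inside it. By (R) and the
bound on $h$, its resistance is at least $\rho(\ell/4)/2\ge\rho/8$,
except with probability $C\beta$. The same holds in $I_-$.

On these events, a current from $s$ to $t$ in the network $\omega+\zeta$
must cross one of the two gaps. So $S:=R_{\omega+\zeta}(s,t)\ge\rho/16$.
In terms of the original state we have shown that
$$
\E[(1+uS)^{-p};S<\rho/16]\le C\beta\,\E[(1+uS)^{-p};S\ge\rho/16]
$$
for every $u$. Integrating with~\eqref{eq:beta} gives
$\E[S^{-\theta};S<\rho/16]\le C\beta\rho^{-\theta}$, and (a) follows.
\end{proof}

At a scale where $\beta$ is small, the network is close to a uniform
wire.

\begin{corollary}\label{cor:wire}
Let $\hat\beta(\ell)\le\beta_0$, $|J|=M\ell$, $s,t\in J$ and $\delta>0$.
Suppose that $\zeta$ does not touch $J$ and that $\Lambda$ contains all
the edges inside $J$ of length at most $\ell$. Except with probability
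$C_{M,\delta}\beta(\ell)$, either an edge of $\omega$ covers $J$ or
$$
\big|R_\omega(s,t)-|t-s|\rho(\ell)/\ell\big|\le\delta\rho(\ell).
$$
\end{corollary}
\begin{proof}
Take $n$ large and $\delta'$ small, depending on $M$ and $\delta$, and
put $\ell'=\ell/n$. By (d),
$n\rho(\ell')=\rho(\ell)(1+O_n(\beta(\ell)))$. Cut $[s,t]$ into
intervals of length $\ell'$ and one shorter interval. All the statements
below hold except with probability $C_{M,\delta}\beta(\ell)$.

By comparison with free states and (e), each interval has resistance at
most $(1+\delta')\rho(\ell')$. This gives the upper bound. By (b) and
(c), all the edges touching $J$ and all the clusters of the division
points formed by edges inside $J$ are shorter than $\delta'\ell'$.
Discard the first and the last two intervals. By (R), (e)
and~\eqref{eq:ind}, the gap in each of the others has resistance at
least $(1-C\delta'^{3/4})\rho(\ell')$. If no edge of $\omega$ covers
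$J$, these gaps are in series. This gives the lower bound.
\end{proof}

\section{Flow of the running coupling}
\label{sec:flow}
In this section and the next, $M\ge10$ is an integer, $\ell\ge1$,
$T=M\ell$, $\rho=\rho(\ell)$ and $\beta=\beta(\ell)$. We assume that
$\hat\beta(\ell)$ and $\eps$ are small enough, depending on $M$. The
constants in $O(\cdot)$ do \emph{not} depend on $M$. We write $o(1)$ for
a quantity which tends to zero with $\hat\beta(\ell)+\eps$ at fixed $M$,
uniformly in the other parameters.

By~\eqref{eq:trivial}, Prop.~\ref{prop:apriori} applies up to scale $T$.
Part (d), used at the multiples of $\ell/n$ with $n$ large, and the
monotonicity of $\rho(\cdot)$ give
\begin{equation}\label{eq:slow}
\rho(t)=(1+o(1))\rho\,t/\ell,\qquad\beta(t)=(1+o(1))\beta
\qquad(\ell\le t\le T).
\end{equation}

We work under a ring state $\PP=\PP_{T,c}$, with frozen edge $\zeta$.
Let $\eta$ be the set of edges of $\omega$ longer than $\ell$, and put
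$\omega^0=\omega\setminus\eta$, $\pi=\PP(\eta=\emptyset)$ and
$\PP^0=\PP(\,\cdot\,|\eta=\emptyset)$.

Cut $[0,T]$ into $M$ blocks of length $\ell$. The clusters of their
endpoints formed by $\omega^0$ leave in block $j$ a gap of length
$\ell_j\ge0$ and resistance $R_j$. Put
$L_j=\rho-r(\ell_j)1_{\ell_j\ge\ell/2}\ge0$. Under both $\PP$ and
$\PP^0$,
\begin{equation}\label{eq:loss}
\E L_j\le C\beta\rho,\qquad
\E(R_{[0,T]}-M\rho)_+^2\le CM\beta\rho^2 .
\end{equation}
The first bound follows from (c), (d) and subadditivity. The second
follows from (e) by comparison with independent free blocks.

For a long edge $e=(s,t,u)$ put
$$
\tau=|e|/\ell,\qquad\chi=1/\tau+\tau/M .
$$
Since $\chi\ge1/M$, any $o(1)$ is $O(\chi)$. Call $(e,\omega^0)$
\emph{regular} if $\tau\le M/2$ and
$$
\big|R_{\omega^0}(v,v')-|v-v'|\rho/\ell\big|\le\rho/10
\qquad\text{for all }v,v'\in\{0,s,t,T\}.
$$
Write $U=R_{\omega^0}(0,T)$ and $S=R_{\omega^0}(s,t)$, and let $G$ be as
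in~\eqref{eq:rank} for $\omega^0$ and $(s',t')=(0,T)$. Then
\begin{equation}\label{eq:two}
R_{\omega^0+e}(0,T)=U-\frac{uG^2}{1+uS},\qquad
S_c:=R_{\omega^0+\zeta}(s,t)=S-\frac{cG^2}{1+cU}.
\end{equation}
For a regular pair, $|U-M\rho|$, $|S-\tau\rho|$ and $|G-\tau\rho|$ are
at most $\rho/5$. Since $S(1-S/U)\le S_c\le S$, both $S_c/(\tau\rho)$
and its inverse are $1+O(\chi)$. Put $b=uS_c/(1+uS_c)$.

\begin{lemma}\label{lem:one}
Let $\A$ be the event that $\eta$ is a single edge $e$ and
$(e,\omega^0)$ is regular. Then $\pi=1-O(M\beta)$ and
$\PP(\eta\ne\emptyset,\A^c)=O(\beta)$. On $\A$ the distribution of
$(\tau,b)$ is
$$
M\beta\,\tau^{-2}(1+O(\chi))\,d\tau\,\nu(db),\qquad1<\tau\le M/2 .
$$
In particular, for $k=1,2$,
\begin{equation}\label{eq:one}
\E[\tau b^k;\A]=M\beta(b_k\log M+O(1)),\qquad
\E[1+\tau\chi;\A]=O(M\beta).
\end{equation}
\end{lemma}
\begin{proof}
By (b), $\E|\eta|=O(M\beta)$. The same bound holds with an additional
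frozen edge, since we may apply (b) to the three intervals cut out by
its endpoints. So~\eqref{eq:gnz} gives
$\E|\eta|(|\eta|-1)=O(M^2\beta^2)=o(\beta)$. By (b) and~\eqref{eq:slow},
an edge with $\tau>M/2$ occurs with probability $O(\beta)$.

On $\{|\eta|=1\}$ the distribution of $(e,\omega^0)$ is
$\pi\lambda(1+uS_c)^{-p}m(de)\PP^0(d\omega^0)$. By~\eqref{eq:beta} this
is
$$
\pi c_0\lambda\,g(t-s)\,S_c^{-\theta}\,ds\,dt\,\nu(db)\,\PP^0(d\omega^0).
$$
For fixed $s,t$ with $\tau\le M/2$, Cor.~\ref{cor:wire} shows that the
pair is regular with $\PP^0$-probability $1-o(1)$. By (a),
$$
\E^0[S_c^{-\theta};\text{not regular}]\le o(1)\rho(\ell\wedge s)^{-\theta},
$$
so these pairs have total probability $o(\beta)$. The regular pairs give
$\tau$ the density
$$
c_0\lambda\,g(\tau\ell)(\tau\rho)^{-\theta}\ell^2(M-\tau)(1+O(\chi))
=M\beta\,\tau^{-2-\eps}(1+O(\chi)),
$$
and $\tau^{-\eps}=1+o(1)$. Eq.~\eqref{eq:one} follows because
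$\int_1^M\chi\,d\tau/\tau\le2$.
\end{proof}

\begin{theorem}\label{th:flow}
Under the assumptions of this section,
\begin{gather}
r(M\ell)=M\rho\,(1-b_1\beta\log M+O(\beta)),\label{eq:rflow}\\
\log\frac{\beta(M\ell)}{\beta(\ell)}
=(\theta b_1\beta-\eps)\log M+O(\beta).\label{eq:flow}
\end{gather}
\end{theorem}
\begin{proof}
Take $c=0$ and write $R=R_{[0,T]}$. Under $\PP^0$, once the clusters are
explored, the gaps carry free states and are in series. So
$M\rho-\sum_j\E^0L_j\le\E^0R\le M\rho$, that is,
$\E^0R=M\rho(1+O(\beta))$. On $\A$, eq.~\eqref{eq:two} gives
$$
R=U-bG^2/S=M\rho-b\tau\rho+O(\rho).
$$
The remaining event has probability $O(\beta)$, and by~\eqref{eq:loss}
it contributes $O(M\beta\rho)$ to $\E(R-M\rho)$. Now~\eqref{eq:one}
gives~\eqref{eq:rflow}. Since $\rho(T)=r(T)(1+O(\beta))$ by (d),
eq.~\eqref{eq:flow} follows.
\end{proof}

\section{Lower bound on the response}
\label{sec:response}
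Define
$$
\psi(t)=\frac1{r(t)}\inf_{c\ge0}\Cov_{t,c}
\big(-(R_{[0,t]}\wedge2\rho(t)),\,N\big).
$$
The infimum and the truncation are there to make the induction close.
By positive correlation,
\begin{equation}\label{eq:psi}
-\lambda\partial_\lambda\log r(t)\ge\psi(t)\ge0 .
\end{equation}

\begin{theorem}\label{th:response}
Under the assumptions of Sec.~\ref{sec:flow} we have
$\psi(t)\ge\lambda/C_M$ for $1/2\le t\le M$, and
\begin{equation}\label{eq:response}
\psi(M\ell)\ge(1+\theta b_1\beta\log M-C\beta)
\inf_{\ell/2\le t\le\ell}\psi(t).
\end{equation}
\end{theorem}
\begin{proof}
For $1/2\le t\le M$, Lemma~\ref{lem:short} gives
$\PP_{t,c}(\omega=\emptyset)\ge1/2$. So $2\rho(t)\ge t$ and the
truncation has no effect. Lemma~\ref{lem:feedback} with
$\Lambda'=\Lambda$ bounds the covariance below by
$\frac\lambda8\int u|e|^2(1+u|e|)^{-p-1}m(de)$, the integral being over
the edges inside $[0,t]$. This proves the first claim.

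Let $\psi_*$ be the infimum in~\eqref{eq:response}. Under
$\PP=\PP_{T,c}$ put $F=-(R_{[0,T]}\wedge2\rho(T))$ and
$f(\eta)=\E[F|\eta]$. Both are increasing, and
\begin{equation}\label{eq:split}
\Cov(F,N)=\E\Cov(F,N|\eta)+\Cov(f(\eta),N).
\end{equation}
The first term carries the response of the blocks to scale $T$. The
second accounts for the extra long edges which this response creates.

\emph{Step 1: reduction to the gaps.} Fix $\eta$ and explore the
clusters of the block endpoints. Consider a gap with $\ell_j\ge\ell/2$
in a block not touched by $\eta$, and let $N_j$ be the number of edges
inside it. Given all the other edges, it is in a ring state, by (R). Let
$\Phi$ be a bounded increasing function which depends on the edges
inside this gap only through $R_j$. Let $k_j(\Phi)\ge0$ be the infimum
of $-\partial\Phi/\partial R_j$ over $0<R_j\le2\rho$, the rest of the
network being fixed. Then $\Phi+k_j(\Phi)(R_j\wedge2\rho(\ell_j))$ is
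non-increasing in $R_j$, and so is positively correlated with $N_j$.
Hence the conditional covariance of $\Phi$ and $N_j$ is at least
$k_j(\Phi)\psi_*r(\ell_j)$.

After the exploration, $N$ is a constant plus $\sum_jN_j$.
Applying~\eqref{eq:explore} first to the exploration and then to each
gap, we obtain
\begin{equation}\label{eq:gaps}
\Cov(\Phi,N|\eta)\ge\psi_*\,
\E\Big[\sum_jk_j(\Phi)(\rho-L_j)\,\Big|\,\eta\Big].
\end{equation}
The sum may run over any set of blocks not touched by $\eta$ for which
$\Phi$ has the stated property.

\emph{Step 2: the first term.} If $\eta=\emptyset$ and
$R_{[0,T]}\le\frac32M\rho$, then $R_{[0,T]}+2\rho\le2\rho(T)$, so
$k_j(F)=1$ for all $j$. By~\eqref{eq:loss}, the condition on $R_{[0,T]}$
fails with probability $O(\beta)$.

On $\A$ the truncation is again inactive. If block $j$ lies outside
$(s,t)$, a change of $R_j$ affects only $U$ in~\eqref{eq:two}, and
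$k_j(F)=1$. If it lies in $[s,t]$, then $U$, $S$ and $G$ all change by
the same amount, and
$$
\frac{\partial R_{[0,T]}}{\partial R_j}
=\Big(1-\frac{uG}{1+uS}\Big)^2\ge(1+uS)^{-2}.
$$
As $R_j$ ranges over $(0,2\rho]$, the resistance $S$ exceeds its actual
value by at most $2\rho$. Hence $k_j(F)\ge(1-b)^2-O(\chi)$. At most two
blocks are touched by $e$, and at most $\tau$ lie in $[s,t]$. So on $\A$
$$
\sum_jk_j(F)\ge M-\tau(2b-b^2)-O(1+\tau\chi).
$$
In both cases $k_j(F)\le1$. Combining~\eqref{eq:gaps}, \eqref{eq:loss}
and Lemma~\ref{lem:one},
\begin{equation}\label{eq:first}
\E\Cov(F,N|\eta)\ge\psi_*M\rho\,
\big(1-(2b_1-b_2)\beta\log M-C\beta\big).
\end{equation}

\emph{Step 3: the second term.} Fix a long edge $e$ with $\tau\le M/2$
and put $\tilde b=u\tau\rho/(1+u\tau\rho)$. Under $\PP^0$ the pair
$(e,\omega^0)$ is regular with probability $1-o(1)$. By monotonicity in
the frozen edges and by~\eqref{eq:two},
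\begin{equation}\label{eq:df}
f(\{e\})-f(\emptyset)\ge\E^0[F(\omega^0+e)-F(\omega^0)]
\ge\tilde b\,\tau\rho\,(1-C\chi).
\end{equation}

Next apply~\eqref{eq:gaps} with $\eta=\emptyset$ to
$\Phi=\varphi_e=(1+uS_c)^{-p}$, using the blocks contained in $[s,t]$.
There are at least $\tau-2$ of them. For such a block,
$$
\frac{\partial S_c}{\partial R_j}=\Big(1-\frac{cG}{1+cU}\Big)^2
\ge1\wedge\Big(\frac{U-G}U\Big)^2 .
$$
Start from a regular pair and let $R_j$ range over $(0,2\rho]$. Then
$U-G$ does not change, $U\le(M+3)\rho$ and $S_c\le(\tau+3)\rho$.
Therefore $k_j(\varphi_e)\ge pu(1+u\tau\rho)^{-p-1}(1-C\chi)$.
With~\eqref{eq:loss} this gives
\begin{equation}\label{eq:dphi}
\Cov^0(\varphi_e,N)\ge\psi_*\,p\,\tilde b\,(1+u\tau\rho)^{-p}(1-C\chi).
\end{equation}

The left-hand sides of~\eqref{eq:df} and~\eqref{eq:dphi} are
non-negative. Insert the two bounds in Lemma~\ref{lem:feedback} and
integrate over $u$ with~\eqref{eq:beta}:
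\begin{equation}\label{eq:second}
\begin{split}
\Cov(f(\eta),N)&\ge\psi_*\rho\,pb_2\,M\beta
\int_1^{M/2}(1-C\chi)\frac{d\tau}\tau\\
&\ge\psi_*M\rho\,(pb_2\beta\log M-C\beta).
\end{split}
\end{equation}

By~\eqref{eq:moments}, $pb_2-(2b_1-b_2)=(\theta-1)b_1$.
Adding~\eqref{eq:first} and~\eqref{eq:second}, we get for every $c$
$$
\Cov(F,N)\ge\psi_*M\rho\,\big(1+(\theta-1)b_1\beta\log M-C\beta\big).
$$
Dividing by~\eqref{eq:rflow} gives~\eqref{eq:response}.
\end{proof}

\section{Localization}
\label{sec:loc}
We now show that the path is localized once the running coupling is much
larger than $\eps$.

\begin{theorem}\label{th:loc}
For every $a>0$ there is $\eps_a>0$ with the following property. If
$\eps\le\eps_a$ and $a\le\beta(\ell_0)\le\hat\beta(\ell_0)\le\beta_0$
for some $\ell_0\ge1$, then $\sup_tr(t)\le C_a\rho(\ell_0)$.
\end{theorem}
\begin{proof}
Put $\Delta_J=\sup_{I\subset J}R_I$. This is decreasing in $\omega$,
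subadditive under concatenation of intervals, and at most $|J|$. Let
$$
\bar\rho(\ell)=\sup_{t\le\ell}\E_t\Delta_{[0,t]},\qquad
\bar\beta(\ell)=\lambda\ell^\sigma\bar\rho(\ell)^{-\theta}.
$$
Up to a remainder of arbitrarily small length, a subinterval of $[0,t]$
is a union of dyadic subintervals, with at most two in each generation.
Bound the largest resistance in a generation by the $\ell^2$ norm of all
of them. Prop.~\ref{prop:apriori} then gives
$$
\bar\rho(\ell_0)\le C\sum_{j\ge0}2^{j/2}\rho(2^{-j}\ell_0)\le C\rho(\ell_0),
$$
so that $\bar\beta(\ell_0)\ge a/C$.

\emph{Step 1: tails.} We claim that
\begin{equation}\label{eq:tail}
\PP_t(\Delta_{[0,t]}>4n\bar\rho(\ell))\le2^{-n}\qquad(t\le\ell,\ n\ge1).
\end{equation}
The argument is that of the Hoffmann-J{\o}rgensen inequality. Let
$y=2\bar\rho(\ell)$, and take the grid made of $t$ and the multiples of
$y$ in $[0,t]$. Let $t_0=0$, and let $t_{i+1}$ be the first grid point
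after $t_i$ with $\Delta_{[t_i,t_{i+1}]}>y$, if there is one. Then
$\Delta_{[t_i,t_{i+1}]}\le2y$, so the event in~\eqref{eq:tail} implies
that $t_n$ exists. Given the edges inside $[0,t_i]$, the point $t_{i+1}$
exists with probability at most $1/2$, by comparison with the free state
and Markov's inequality.

\emph{Step 2: growth of the coupling.} Let $\ell\ge1$ and
$\bar\rho=\bar\rho(\ell)$. Cut an interval of length at most $k\ell$
into full blocks of length $\ell$ and possibly one shorter block. By
Lemma~\ref{lem:mono}, its free state dominates the following process.
First sample independent free states in the blocks, with union $\omega'$
and with values $\Delta_i$ of $\Delta$. Then add Poisson edges between
different blocks, with intensity $\lambda\varphi_e(\omega')m(de)$. Call
such an edge a \emph{bridge} if $u\ge1/\bar\rho$. If $0<j-i\le n$ and
$\Delta_i+\dots+\Delta_j\le K\bar\rho$, the mean number of bridges
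between the full blocks $i$ and $j$ is at least
$\bar\beta(\ell)/C_{n,K}$.

Suppose that $\bar\beta(\ell)\ge a/C$. Consider a group of five
consecutive full blocks and put $V=\Delta_2+\Delta_3+\Delta_4$. The
resistance of the group is at most $\Delta_1+V+\Delta_5$. A bridge
between its first and last blocks allows us to replace $V$ by
$V\wedge\bar\rho$. By~\eqref{eq:tail} there is an absolute constant $K$
with $\E[V;V>K\bar\rho]\le\bar\rho/2$. With probability at least $1/4$,
independently of $V$, we have $\Delta_1,\Delta_5\le2\bar\rho$. So when
$V\le K\bar\rho$, the bridge has conditional probability at least some
$q_a>0$. The mean resistance of the group is thus at most
$$
2\bar\rho+\E V-q_a(\E V-\tfrac32\bar\rho)\le(5-\tfrac32q_a)\bar\rho .
$$
Any subinterval consists of whole groups and at most ten further blocks
or parts of blocks. By~\eqref{eq:tail},
$\E\max_i\Delta_i\le C\bar\rho\log k$. For $k$ large, depending on $a$,
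we get $\bar\rho(k\ell)\le(1-q_a/5)k\bar\rho$, and hence
$$
\bar\beta(k\ell)\ge k^{-\eps}(1-q_a/5)^{-\theta}\bar\beta(\ell).
$$
For small $\eps_a$ the factor is at least $(1-q_a/5)^{-\theta/2}$. So
for any $B$, a bounded number of iterations leads to a scale $\ell_1$
with $\bar\beta(\ell_1)\ge B$ and
$\bar\rho(\ell_1)\le C_{a,B}\rho(\ell_0)$.

\emph{Step 3: large coupling.} If every pair of full blocks is joined by
a bridge, then $\Delta\le4\max_i\Delta_i+\bar\rho$. In any case
$\Delta\le\sum_i\Delta_i$. For $K$ large, depending on $k$, the event
$\sum_i\Delta_i>K\bar\rho$ contributes at most $\bar\rho$ to $\E\Delta$.
Therefore
$$
\bar\rho(k\ell)\le\big(C\log k+Kk^2e^{-\bar\beta(\ell)/C_{k,K}}\big)\bar\rho .
$$
Fix $k$ and then $B\ge1$ so that the bracket is at most $k^{\theta/8}$
when $\bar\beta(\ell)\ge B$. Since $\sigma>\theta/8$, this condition is
preserved under $\ell\mapsto k\ell$. We conclude that
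\begin{equation}\label{eq:smallpower}
\bar\rho(t)\le C(t/\ell_1)^{\theta/8}\bar\rho(\ell_1)\qquad(t\ge\ell_1).
\end{equation}

\emph{Step 4: block averages.} Let $I_1,I_2$ be adjacent intervals of
length $t\ge\ell_1$. Work with one component of the path, and let $Y$ be
the difference of its averages over $I_2$ and $I_1$. The variance of $Y$
under $\mu^\omega$ decreases with $\omega$, so we may use the two-step
process above. Put $V=\Delta_{I_1}+\Delta_{I_2}$. The edges between
$I_1$ and $I_2$ with $u\ge1/V$ contain a Poisson family whose endpoints
$(s_i,t_i)$ are independent and uniform in $I_1\times I_2$, with mean
number $\lambda t^\sigma V^{-\theta}/C$.

Suppose that this family has $n\ge1$ edges, and let
$Y_n=\frac1n\sum_iX_{s_it_i}$. These edges alone force
$\Var Y_n\le V/n$. Under $\mu^{\omega'}$, the variance of $Y-Y_n$
averaged over the endpoints is at most $V/n$, and adding edges lowers
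it. If $n=0$ then $\Var Y\le V$. So for every $n$ the mean variance of
$Y$ is at most $8V/(n+1)$. By~\eqref{eq:tail} and~\eqref{eq:smallpower},
for any $J\supset I_1\cup I_2$,
$$
\E^{\mu_{\lambda,J}}Y^2\le\frac{C\,\E V^{1+\theta}}{\lambda t^\sigma}
\le C(t/\ell_1)^{-\theta/2}\bar\rho(\ell_1).
$$

Finally let $T\ge\ell_1$, and halve $J=[0,T]$ repeatedly until the
pieces have length in $[\ell_1,2\ell_1)$. The position at either end of
$J$ differs from the average over its piece by at most
$C\bar\rho(\ell_1)^{1/2}$ in $L^2$. The $L^2$ norms of the differences
between averages over successive dyadic intervals are bounded by a
geometric series. Hence $r(T)\le C\bar\rho(\ell_1)$. For $T<\ell_1$ this
bound is immediate.
\end{proof}

\section{Critical behavior}
\label{sec:critical}
We can now describe the transition. Recall that
$\kappa=(2-\gamma)/\theta=1-\eps/\theta$. In this section the constants,
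including those implied by $\asymp$, may also depend on $\eps$ and on
the parameter $\delta$ below.

\begin{theorem}\label{th:main}
Let $d\ge1$, $0<\theta<\min(1,d/2)$ and $\gamma=2-\theta+\eps$. For
every sufficiently small $\eps>0$ there is $\lambda_c\in(0,\infty)$ such
that the following holds under $\mu_\lambda$.
\begin{itemize}
\item[(a)] If $\lambda<\lambda_c$, then $L^{-1/2}X_{Ls,Lt}$ converges
weakly as a process, when $L\to\infty$, to the increments of a Brownian
motion with covariance $D(\lambda)\,\mathrm{Id}$, where $D(\lambda)>0$.
\item[(b)] If $\lambda=\lambda_c$, then $\E|X_{0t}|^2\asymp t^\kappa$
for $t\ge1$. The processes $L^{-\kappa/2}X_{Ls,Lt}$ are tight, and none
of their limit points as $L\to\infty$ is Gaussian.
\item[(c)] If $\lambda>\lambda_c$, then $\sup_t\E|X_{0t}|^2<\infty$.
\end{itemize}
Moreover
$$
\lim_{\eps\to0}\frac{\lambda_c}\eps
=\frac{2^\theta\,\Gamma(d/2+1)}{\theta^2\,\Gamma(d/2-\theta)} .
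$$
\end{theorem}

\begin{proof}
Put $\beta_*=\eps/(\theta b_1)$ and fix $0<\delta<1/100$. By
Thms.~\ref{th:flow} and~\ref{th:response} and eq.~\eqref{eq:slow}, we
can choose $M$ large and then $\beta_1\le\beta_0$ small so that, whenever
$\ell\ge1$ and $\hat\beta(\ell),\eps\le\beta_1$,
\begin{gather}
\log\frac{\beta(M\ell)}{\beta(\ell)}
=\Big((1+\vartheta)\frac{\beta(\ell)}{\beta_*}-1\Big)\eps\log M
\quad\text{with }|\vartheta|\le\delta/2,\label{eq:A}\\
|\beta(t)/\beta(\ell)-1|\le\delta/4\qquad(\ell\le t\le M\ell),\label{eq:B}\\
\psi(M\ell)\ge\Big(1+(1-\delta)\frac{\beta(\ell)}{\beta_*}\eps\log(2M)\Big)
\inf_{\ell/2\le t\le\ell}\psi(t).\label{eq:C}
\end{gather}
Take $\eps$ so small that $4\beta_*<\beta_1$, that Thm.~\ref{th:loc}
applies with $a=\beta_1/2$, and that
$1+(1-4\delta)\eps\log(2M)\ge(2M)^{(1-5\delta)\eps}$.

\emph{Step 1: three types of trajectory.} For $t\le\ell$ we have
\begin{equation}\label{eq:crude}
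0\le-\lambda\partial_\lambda\log r(t)
=\Cov_t(-R_{[0,t]},N)/r(t)\le\E_\ell N .
\end{equation}
So $\beta(\ell)$ is continuous and increasing in $\lambda$. Consider the
interval of couplings for which $\beta(1)<2\beta_*$. By~\eqref{eq:B},
the three relations apply along the sequence $\beta(M^n)$ until it
exceeds $\beta_1/2$.

If the sequence first leaves $[(1-\delta)\beta_*,(1+\delta)\beta_*]$
downwards, then by~\eqref{eq:A} every later step multiplies it by at
most $M^{-\delta\eps/4}$. If it first leaves upwards, every step
multiplies it by at least $M^{\delta\eps/4}$ until it exceeds
$\beta_1/2$. Call the corresponding sets of couplings $A_-$ and $A_+$.
Then $\lambda\in A_+$ if and only if $\beta(M^n)>(1+\delta)\beta_*$ for
some $n$. Also $\lambda\in A_-$ if and only if, for some $n$,
$\beta(M^n)<(1-\delta)\beta_*$ and $\max_{j\le n}\beta(M^j)<\beta_1/2$.
Both sets are therefore open. They are disjoint and non-empty, so the
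set $A_0$ of couplings with
$$
|\beta(M^n)/\beta_*-1|\le\delta\qquad\text{for all }n
$$
is non-empty. By monotonicity it is an interval.

\emph{Step 2: sharpness.} Suppose that $|\beta(t)/\beta_*-1|\le3\delta$
for $1\le t\le T$. Then the factor in~\eqref{eq:C} is at least
$(2M)^{(1-5\delta)\eps}$ for $1\le\ell\le T$. Induction from the first
claim of Thm.~\ref{th:response}, together with~\eqref{eq:psi}, gives
\begin{equation}\label{eq:unstable}
-\lambda\partial_\lambda\log r(T)\ge C^{-1}T^{(1-5\delta)\eps}.
\end{equation}
On $A_0$ this holds for every $T\ge1$. On the other hand
$r(T)\asymp\rho(T)\asymp T^\kappa$ uniformly on $A_0$, by the definition
of $\beta$. Integrating~\eqref{eq:unstable} over $A_0$ and letting
$T\to\infty$, we see that $A_0$ is a single point $\lambda_c$. By
monotonicity, $A_-$ lies below it and $A_+$ above it.

At $\lambda_c$ we have $|\beta(1)/\beta_*-1|\le\delta$ and
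$\beta(1)=c_0\lambda_c(1+O(\lambda_c))$. Statements (a)--(c)
characterize $\lambda_c$, so it does not depend on $\delta$. This gives
the limit of $\lambda_c/\eps$.

\emph{Step 3: mean square displacement.} Lemma~\ref{lem:mono} gives the
first bound below. Prop.~\ref{prop:apriori}(a) and Jensen's inequality
give the second:
\begin{equation}\label{eq:msd}
\begin{aligned}
\E^{\mu_\lambda}|X_{0t}|^2&\le d\,r(t),\\
\E^{\mu_\lambda}|X_{0t}|^2&\ge C^{-1}\rho(\ell)
\quad\text{if }t\ge\ell\text{ and }\hat\beta(\ell)\le\beta_0 .
\end{aligned}
\end{equation}
This proves the first claim in (b). With Thm.~\ref{th:loc} it proves (c)
on $A_+$, and then for all larger couplings by monotonicity.

\emph{Step 4: the CLT.} For $\lambda<\lambda_c$ the running coupling
decays like a power of $t$. The limit $D(\lambda)=\lim r(t)/t$ exists by
subadditivity. It equals $\lim\rho(t)/t$, and it is positive
by~\eqref{eq:rflow} and Prop.~\ref{prop:apriori}(d). By
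Prop.~\ref{prop:apriori}(b), the probability that some edge covers a
given interval of length $L$ is at most $C\sum_{j\ge0}\beta(2^jL)$,
which tends to zero. Cor.~\ref{cor:wire} then shows that
$L^{-1}R_\omega(Ls,Lt)\to D(\lambda)|t-s|$ in $\PP_J$-probability,
uniformly in $J\supset[Ls,Lt]$. By polarization and~\eqref{eq:mixture}
the finite-dimensional distributions converge. Tightness follows from
$R_\omega(s,t)\le|t-s|$.

\emph{Step 5: critical limits.} At $\lambda_c$,
Prop.~\ref{prop:apriori}(e) gives
$\E|X_{0t}|^4\le C\rho(t)^2\le Ct^{2\kappa}$ for all $t>0$. As
$2\kappa>1$, the rescaled processes are tight. In any limit point, the
increment over $[0,1]$ is a mixture of centered Gaussians. The law of
the variance is a limit point of the laws of $L^{-\kappa}R_\omega(0,L)$,
and it has positive mean by~\eqref{eq:msd} and uniform integrability. It
suffices to show that this law is not a point mass.

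Fix $0<y<1/3$. Cut $[0,L]$ into two end blocks of length $yL$ and a
middle block, and use the two-step process of Sec.~\ref{sec:loc}. With
probability at least $1/2$, the end blocks have $\Delta\le C\rho(yL)$
and the middle one has $\Delta\le C\rho(L)$. Since $\beta(L)\asymp1$,
the end blocks are then joined by an edge with $u\ge1/\rho(yL)$ with
probability at least $1/C_y$, for all large $L$. In that case
$R_\omega(0,L)\le Cy^\kappa L^\kappa$. So the law of the variance
charges every neighborhood of zero, and it is not a point mass.
\end{proof}

Near $\lambda_c$ both phases are governed by one diverging time scale.

\begin{theorem}\label{th:near}
Let $\delta>0$ and let $\eps$ be small enough, depending on $\delta$.
For $\lambda\ne\lambda_c$ close to $\lambda_c$ there is
$\xi=\xi(\lambda)$ with
\begin{equation}\label{eq:xi}
C^{-1}|\lambda-\lambda_c|^{-1}\le\xi\le
C|\lambda-\lambda_c|^{-(1+\delta)/\eps}
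\end{equation}
such that, uniformly in $\lambda$,
$$
\E^{\mu_\lambda}|X_{0t}|^2\asymp
\begin{cases}
t^\kappa&\text{if }1\le t\le\xi,\\
\xi^{\kappa-1}\,t&\text{if }t\ge\xi\text{ and }\lambda<\lambda_c,\\
\xi^\kappa&\text{if }t\ge\xi\text{ and }\lambda>\lambda_c .
\end{cases}
$$
In particular $\sup_t\E^{\mu_\lambda}|X_{0t}|^2\to\infty$ as
$\lambda\downarrow\lambda_c$, and for $\lambda<\lambda_c$ the effective
mass satisfies
$$
C^{-1}(\lambda_c-\lambda)^{-\eps/\theta}\le D(\lambda)^{-1}
\le C(\lambda_c-\lambda)^{-(1+\delta)/\theta}.
$$
\end{theorem}
\begin{proof}
Keep the notation of the previous proof, and let $\xi$ be the first
$M^n$ with $|\beta(M^n)/\beta_*-1|>2\delta$. It is finite, and it is
larger than $1$ when $\lambda$ is close to $\lambda_c$. By~\eqref{eq:B}
we have $|\beta(t)/\beta_*-1|\le3\delta$ on $[1,\xi]$. By monotonicity
the same holds on $[1,\xi]$ for all couplings between $\lambda$ and
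$\lambda_c$. For these couplings $r(t)\asymp\rho(t)\asymp t^\kappa$ on
$[1,\xi]$.

Integrating~\eqref{eq:unstable} with $T=\xi$ gives
$|\lambda-\lambda_c|\,\xi^{(1-5\delta)\eps}\le C$. After renaming
$\delta$, this is the upper bound in~\eqref{eq:xi}. For the lower bound,
\eqref{eq:gnz} and Prop.~\ref{prop:apriori}(a), used at scales at most
$1$, give $\E_\xi N\le C\xi$. The values of $\log\beta(\xi)$ at
$\lambda$ and at $\lambda_c$ differ by at least $\delta/2$.
So~\eqref{eq:crude} gives $\delta/2\le C\xi|\lambda-\lambda_c|$.

If $\lambda<\lambda_c$, then $\sum_{j\ge0}\beta(M^j\xi)\le C$.
By~\eqref{eq:rflow} and Prop.~\ref{prop:apriori}(d),
$\rho(t)/t\asymp\rho(\xi)/\xi$ for $t\ge\xi$. Hence
$D(\lambda)\asymp\xi^{\kappa-1}=\xi^{-\eps/\theta}$. If
$\lambda>\lambda_c$, the running coupling exceeds $\beta_1/2$ within a
bounded number of steps after $\xi$, and Thm.~\ref{th:loc} gives
$\sup_tr(t)\le C\rho(\xi)$. In both cases~\eqref{eq:msd} concludes the
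proof.
\end{proof}

\begin{remark}
Linearizing~\eqref{eq:flow} at $\beta_*$ suggests that the upper bounds
in Thm.~\ref{th:near} have the right exponents to leading order in
$\eps$. For the Coulomb potential the mass would then diverge with an
exponent close to $2$. We have not proved the matching lower bounds, nor
the uniqueness of the limit point in Thm.~\ref{th:main}(b).
\end{remark}

\begin{thebibliography}{99}

\bibitem{BMSV} R.~Bazaes, C.~Mukherjee, M.~Sellke and S.~R.~S.~Varadhan.
Effective mass of the Fr\"ohlich polaron and the Landau--Pekar--Spohn
conjecture. arXiv:2307.13058.

\bibitem{BP} V.~Betz and S.~Polzer. A functional central limit theorem
for polaron path measures. \emph{Comm. Pure Appl. Math.} 75, 2022.

\bibitem{BSS} V.~Betz, T.~Schmidt and M.~Sellke. Mean square
displacement of Brownian paths perturbed by bounded pair potentials.
arXiv:2312.02709.

\bibitem{BS} V.~Betz and H.~Spohn. A central limit theorem for Gibbs
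measures relative to Brownian motion. \emph{Probab. Theory Related
Fields} 131, 2005.

\bibitem{BK} M.~Biskup and R.~Koteck\'y. Phase coexistence of gradient
Gibbs states. \emph{Probab. Theory Related Fields} 139, 2007.

\bibitem{DFH} J.~Ding, Z.~Fan and L.-J.~Huang. The polynomial growth of
effective resistances in one-dimensional critical long-range
percolation. arXiv:2504.21378.

\bibitem{FZ} M.~P.~A.~Fisher and W.~Zwerger. Ground-state symmetry of a
generalized polaron. \emph{Phys. Rev. B} 34, 1986.

\bibitem{GK} H.-O.~Georgii and T.~K\"uneth. Stochastic comparison of
point random fields. \emph{J. Appl. Probab.} 34, 1997.

\bibitem{GL} B.~Gerlach and H.~L\"owen. Analytical properties of polaron
systems or: Do polaronic phase transitions exist or not? \emph{Rev. Mod.
Phys.} 63, 1991.

\bibitem{Gub} M.~Gubinelli. Gibbs measures for self-interacting Wiener
paths. \emph{Markov Process. Related Fields} 12, 2006.

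\bibitem{Kost} J.~M.~Kosterlitz. Phase transitions in long-range
ferromagnetic chains. \emph{Phys. Rev. Lett.} 37, 1976.

\bibitem{Muk} C.~Mukherjee. Central limit theorem for Gibbs measures on
path spaces including long range and singular interactions and
homogenization of the stochastic heat equation. \emph{Ann. Appl.
Probab.} 32, 2022.

\bibitem{MV} C.~Mukherjee and S.~R.~S.~Varadhan. Identification of the
polaron measure I: fixed coupling regime and the central limit theorem
for large times. \emph{Comm. Pure Appl. Math.} 73, 2020.

\bibitem{SS} T.~Schmidt and M.~Sellke. On anti-confinement estimates for
self-repelling random walks. arXiv:2602.14497.

\bibitem{Sellke} M.~Sellke. Almost quartic lower bound for the
Fr\"ohlich polaron's effective mass via Gaussian domination.
arXiv:2212.14023.

\bibitem{Spohn86} H.~Spohn. Roughening and pinning transitions for the
polaron. \emph{J. Phys. A} 19, 1986.

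\bibitem{Spohn87} H.~Spohn. Effective mass of the polaron: a functional
integral approach. \emph{Ann. Physics} 175, 1987.

\bibitem{SO} Stochastic ordering in regular polaron models. Preprint,
arXiv:2612.31571.

\end{thebibliography}

\end{document}
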